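\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Set theoretic complete intersection for threefolds]{Set theoretic complete intersection for threefolds in a smooth affine algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a smooth affine domain over an algebraically closed field of characteristic zero, and let $I$ be a local complete intersection ideal of height $n\ge 7$ with $\d\relax$$\dim A/I\le 3$. We prove that $I$ has the same radical as a local complete intersection ideal with free conormal module. We deduce that $I$ is a set theoretic complete intersection whenever its cycle class is torsion. In particular, every local complete intersection threefold in $\mathbb A^N$, $N\ge 10$, is a set theoretic complete intersection.
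\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a smooth affine domain over an algebraically closed field, and let $I$ be a local complete intersection ideal of height $n$. If $V(I)$ is a curve, the construction of Ferrand and Szpiro \cite{Fe,Sz} replaces $I$ by an ideal with the same radical and free conormal module. The number of equations can then be studied through projective $A$-modules. If $V(I)$ is irreducible and is cut out by $n$ equations, its class in the Chow group is torsion. This leads to the following question.

\begin{question}\label{qu0}
Suppose that the class of $V(I)$ in $CH^n(\Spec A)$ is torsion. Must $I$ be a set theoretic complete intersection?
\end{question}

For curves in affine space the answer is yes, by the work of Ferrand, Szpiro, Boraty\'nski and Mohan Kumar \cite{Fe,Sz,Bo1,MK}. Zeng \cite{Ze} treated curves in a smooth affine $\mathbb C$-algebra with free conormal module and torsion class in $K_0(A)$. His main theorem applies when $2n\ge \dim A+3$ and $I$ is the image of a module $P$ with $P\oplus A\cong A^{n+1}$. These hypotheses force $I/I^2$ to be free. For surfaces in affine space over $\overline{\mathbb F}_p$ the answer is again yes, by Bloch, Murthy and Szpiro \cite{BMS} and Das \cite{Da}. See \cite{Ly,MZ} for related results.

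The difficulty in higher dimension is the conormal module. A step of the Ferrand--Szpiro construction changes its class by $[L^2]-[L]$ for a line bundle $L$, so it cannot remove classes that do not come from line bundles. In this note we carry out such steps on ramified double covers, and on towers of two double covers, and push them down. This answers Question \ref{qu0} for threefolds of codimension at least seven, with no condition on $I/I^2$.

\begin{theorem}\label{thm0}
Let $A$ be a smooth affine domain over an algebraically closed field $k$ of characteristic zero. Let $I$ be a local complete intersection ideal of height $n\ge 7$ with $\dim A/I\le 3$.
\begin{enumerate}
\item There is a local complete intersection ideal $J$ with $\sqrt J=\sqrt I$ and $J/J^2$ free.
\item If the class of $V(I)$ in $CH^n(\Spec A)$ is torsion, in particular if $[A/I]$ is torsion in $K_0(A)$, then $I$ is a set theoretic complete intersection.
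\end{enumerate}
In particular, every local complete intersection threefold in $\mathbb A^N_k$, $N\ge 10$, is a set theoretic complete intersection.
\end{theorem}

We do not settle Question \ref{qu0} when $\dim A/I\ge 4$, nor for threefolds of codimension less than seven.

Rings are commutative and Noetherian, and projective modules are finitely generated of constant rank. We write $SK_0$ for the group of classes of rank zero and trivial determinant. For a module $E$ of rank two we put $\beta(E)=[E]-2$.

\section{Main theorem}

Boraty\'nski \cite{Bo2} showed that a smooth subvariety of affine space is a set theoretic complete intersection exactly when the zero section of its normal bundle is one. We adopt this point of view.

Let $V,V'$ be projective modules over a ring $R$. A \emph{polynomial map} $\Phi:V\to V'$ is an element of $\Sym(V^*)\otimes V'$. We call it \emph{anisotropic} if, for every field $K$ over $R$ and every $v\in V\otimes K$, we have $\Phi(v)=0$ exactly when $v=0$. Two such maps are \emph{homotopic} if they are the values at $\tau=0$ and $\tau=1$ of a single anisotropic map over $R[\tau]$.

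We write $V\leadsto V'$ if $V$ and $V'$ have the same rank and there is an anisotropic map $V\to V'$. This relation is transitive and compatible with direct sums, and $L\leadsto L^2$ for every invertible module $L$. If $\Phi:V\to R^n$ is anisotropic and $v\in V$, the entries of $\Phi(v)$ generate the order ideal of $v$ up to radical. Theorem \ref{thm0} will therefore follow from a positive answer to the next question.

\begin{question}\label{qu}
Let $A$ and $I$ be as in Theorem \ref{thm0}, and let $S$ be the $I$-adic completion of $A$. Does $P\leadsto S^n$ hold for every projective $S$-module $P$ of rank $n\ge 7$?
\end{question}

We begin with a form of Quillen's patching argument \cite{Qu}.

\begin{lemma}\label{patch}
Let $Ra+Rb=R$. Let $\Phi_a:V_a\to V'_a$ and $\Phi_b:V_b\to V'_b$ be anisotropic maps that are homotopic over $R_{ab}$. Then there is an anisotropic map $V\to V'$ congruent to $\Phi_a$ modulo $b$ and to $\Phi_b$ modulo $a$. If the homotopy and the two maps are linear, this map can be taken linear.
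\end{lemma}

\begin{proof}
Let $W=\Sym(V^*)\otimes V'$, or $W=V^*\otimes V'$ in the linear case. Let $H(\tau)$ be the homotopy. Choose $\theta\in b^NR$ with $1-\theta\in a^NR$. Since $H(\tau)-\Phi_a$ is divisible by $\tau$, for large $N$ the element $H(\theta)\in W_{ab}$ comes from an element of $\Phi_a+bW_a$. Expanding in powers of $1-\tau$ shows that it also comes from an element of $\Phi_b+aW_b$. These two elements glue to an element of $W$. Over any field it specializes to $\Phi_a$, to $\Phi_b$, or to a value of $H$, so it is anisotropic.
\end{proof}

An anisotropic linear map between modules of the same rank is an isomorphism. We shall use the linear case in this way.

Call a polynomial map $R^r\to R^r$ \emph{tame} if it is obtained from the tuple of coordinates $(x_1,\dots,x_r)$ by a sequence of the following moves:
\begin{itemize}
\item[(E)] add to one entry a multiple of another, with coefficient in the ring $R[x_1,\dots,x_r]$;
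\item[(U)] multiply an entry by a unit of $R$;
\item[(S)] square an entry.
\end{itemize}
Tame maps are anisotropic. Permutations of the entries are products of moves (E) and (U).

\begin{lemma}\label{transplant}
Let $\Phi:V\to V'$ be an anisotropic map between modules of rank $r\ge2$, and let $s\in R$. Suppose that $V_s$ and $V'_s$ have bases in which $\Phi$ is tame. Let $F$ be projective of rank $r-1$ with $F/sF$ free. Then there are modules $V_1\leadsto V_1'$ with
\[
[V_1]-[V]=[V_1']-[V']=[F]-(r-1).
\]
\end{lemma}

\begin{proof}
After inserting moves (E), we may assume that (U) and (S) are applied only to the last entry. Multiply the coefficient of every move (E) by $1-\tau$. This is a homotopy over $R_s$ from $\Phi$ to a map $(x_1,\dots,x_{r-1},cx_r^m)$ with $c$ a unit.

Choose $a\equiv1\pmod s$ such that $F_a$ is free, and fix a basis of $F_a$. Let $V_1$ be obtained by gluing $V_a$ to $(F\oplus R)_s$ through the chosen bases over $R_{as}$, and define $V_1'$ in the same way. Apply Lemma \ref{patch} to $\Phi$ over $R_a$ and to $(y,z)\mapsto(y,cz^m)$ over $R_s$. It gives $V_1\leadsto V_1'$.

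The bases give an isomorphism $V_1\oplus R^r\to V\oplus(F\oplus R)$ of the form $(x,y)\mapsto(x,y)$ over $R_a$, and one of the form $(x,y)\mapsto(-y,x)$ over $R_s$. Over $R_{as}$ they differ by a matrix in $SL_{2r}(\mathbb Z)=E_{2r}(\mathbb Z)$, so they are linearly homotopic. By Lemma \ref{patch}, $V_1\oplus R^r\cong V\oplus F\oplus R$. The same argument applies to $V_1'$.
\end{proof}

\begin{convention}
From now on $2$ is invertible in $R$. For $\delta\in R$, let $B=R[t]/(t^2-\delta)$, with norm $N(X+Yt)=X^2-\delta Y^2$. A \emph{normed module} is an invertible $B$-module $M$ with an identification $\bigwedge^2_RM=R$. Its powers $M^m$ are taken over $B$, and $\beta(M)$ is computed in $K_0(R)$. We put $q(v)=v\wedge tv$, so that $q(bv)=N(b)q(v)$ for $b\in B$.
\end{convention}

An element $v$ generates $M$ at the primes above $\fp\in\Spec R$ exactly when $q(v)\notin\fp$. In particular, if $v$ generates $M/tM$, then $q(v)$ is comaximal with $\delta$.

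\begin{lemma}\label{normed}
Let $M$ be a normed module and let $m\ge1$.
\begin{enumerate}
\item $M^m$ is normed, with $q(v^m)=q(v)^m$.
\item $M^2/tM^2$ is free over $B/tB$.
\item If $\beta(M)^2=0$, then $\beta(M^m)=m^2\beta(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $\Spec R$, choose a generator $e$ of $M$. The rule $e^m\wedge te^m\mapsto q(e)^m$ does not depend on $e$, which gives (1). Since $N(b)\equiv b^2\pmod t$, the class of $e^2/q(e)$ modulo $t$ does not depend on $e$, which gives (2).

The kernel of $M\otimes_RB\to M$ is $M^{-1}$, as one sees by taking determinants. By the projection formula, $[M][M^m]=[M^{m+1}]+[M^{m-1}]$ in $K_0(R)$. With $\beta_m=\beta(M^m)$, this reads
\[
\beta_{m+1}+\beta_{m-1}=2\beta_m+2\beta_1+\beta_1\beta_m .
\]
As $\beta_0=0$, (3) follows by induction.
\end{proof}

Let $E$ have rank two and trivial determinant, and let $\varphi$ be an endomorphism of $E$ of trace zero that vanishes at no point. Then $\varphi^2$ is a scalar $\delta$, and $\varphi$ has a cyclic vector at every point. Letting $t$ act as $\varphi$ makes $E$ a normed module. We call $E$ \emph{special} if $E_a$ and $E_b$ are free for some $a,b$ with $Ra+Rb=R$.

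\begin{lemma}\label{special}
A special module $E$ has such an endomorphism $\varphi$. It can be chosen congruent modulo $a$ to $\operatorname{diag}(1,-1)$ in a basis of $E_b$.
\end{lemma}

\begin{proof}
Take $\varphi_a=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in a basis of $E_a$, and $\varphi_b=\operatorname{diag}(1,-1)$ in a basis of $E_b$. Over $R_{ab}$ and in the second basis, $\varphi_a$ is a unit multiple of $\left(\begin{smallmatrix}-xy&x^2\\-y^2&xy\end{smallmatrix}\right)$ with $(x,y)$ unimodular. View it as a vector in $\mathfrak{sl}_2(R_{ab})=R_{ab}^3$. Two of its entries generate the unit ideal, so elementary transformations carry it to $\varphi_b$. Now apply Lemma \ref{patch} to the corresponding linear maps $R\to\mathfrak{sl}(E)$.
\end{proof}

The map $v\mapsto v^m$ from $M$ to $M^m$ fails to be anisotropic over $R$ where $\delta=0$. The next two propositions repair this with one extra variable.

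\begin{proposition}\label{power}
If $M$ is normed and $m\ge 2$ is even, then $M\oplus R\leadsto M^m\oplus R$.
\end{proposition}

\begin{proof}
By Lemma \ref{normed} there is $\sigma\in M^m$ such that $s=q(\sigma)$ is comaximal with $\delta$. Over $R_\delta$ put
\[
\Phi(v,z)=\bigl(t^{1-m}v^m-z\sigma,\ (-\delta)^{m-1}z^2\bigr).
\]
This map is anisotropic, because $B\otimes K$ is reduced when $\delta\ne0$ in $K$.

Over $R_s$ use the basis $\sigma,t\sigma,1$ of the target. Over $R_{s\delta}$ write $t^{1-m}v^m=(w_0+w_1t)\sigma$, where $w_0,w_1$ are forms of degree $m$ in $v$. Applying $q$ gives
\[
q(v)^m/s=(-\delta)^{m-1}(w_0^2-\delta w_1^2).
\]
Hence
\[
\Phi=\bigl(w_0-z,\ w_1,\ (-\delta)^{m-1}z^2\bigr)=e\cdot\bigl(q(v)^m/s,\ w_1,\ z-w_0\bigr),
\]
where $e$ is a product of elementary matrices with polynomial entries.

Let $\ell(b)$ denote the coefficient of $t$ in $b\in B$. Write $\sigma^{-1}=\sum_i\lambda_{i1}\cdots\lambda_{im}$ with $\lambda_{ij}\in M_s^{-1}$, and define a form over $R_s$ by
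\[
f(v)=2^{m-1}\sum_i\prod_j\ell(\lambda_{ij}v).
\]
Let $K$ be a field over $R_s$, and let $0\ne v\in M\otimes K$ satisfy $q(v)=0$. We claim that $f(v)\ne0$, and that $f(v)=w_1(v)$ if $\delta\ne0$ in $K$.

Identify $M\otimes K$ with $B\otimes K$. Then $\sigma^{-1}$ is a unit $u$, and $v$ is a nonzero nonunit. So $Y=\ell(v)\ne0$, and $bv=\chi(b)v$ for a $K$-algebra homomorphism $\chi:B\otimes K\to K$. Therefore $f(v)=2^{m-1}\chi(u)Y^m\neq 0$. Since $N(v)=0$, we have $v^2=2Ytv$. If $\delta\ne0$, it follows that $ut^{1-m}v^m=(2Y)^{m-1}\chi(u)v$, and the coefficient of $t$ here is $f(v)$. This proves the claim.

By the claim, $\Psi=(q(v)^m/s,\ f,\ z)$ is anisotropic over $R_s$. Choose a product $e(\tau)$ of elementary matrices with $e(0)=e$ and $e(1)=1$. The claim also shows that
\[
e(\tau)\cdot\bigl(q(v)^m/s,\ (1-\tau)w_1+\tau f,\ z-(1-\tau)w_0\bigr)
\]
is a homotopy from $\Phi$ to $\Psi$. Lemma \ref{patch} completes the proof.
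\end{proof}

\begin{proposition}\label{formula}
Let $M$ be normed, let $\mu\in M$ and $s=q(\mu)$, and suppose that $\lambda s^4+\eta\delta=1$ with $\lambda,\eta\in R$. For every invertible $R$-module $L$, the formula
\[
\Pi(v,z)=\bigl(v^2-z\,t\mu^2,\ \eta z^2-4\lambda(\mu\wedge v)^4\bigr)
\]
defines an anisotropic map $(M\otimes L)\oplus L^2\to(M^2\otimes L^2)\oplus L^4$. It is tame wherever $s$ is invertible and $L$ is trivialized, and the moves \textup{(U)} involve only the units $-1$ and $-4$.
\end{proposition}

\begin{proof}
If $v$ and $z$ have weights $1$ and $2$, the two components are homogeneous of weights $2$ and $4$. So the map is well defined, and we may assume $L=R$.

Over $R_s$ write $v=(X+Yt)\mu$, so that $\mu\wedge v=sY$. In the basis $\mu^2,t\mu^2,1$, the first two entries of $\Pi$ are
\[
g=X^2+\delta Y^2,\qquad h=2XY-z .
\]
Modulo $(g,h)$ we have $z^2\equiv4X^2Y^2\equiv-4\delta Y^4$. The third entry is therefore congruent to $-4(\eta\delta+\lambda s^4)Y^4=-4Y^4$. The sequence
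\[
(X,Y,z)\to(X,Y,h)\to(X^2,Y,h)\to(g,Y,h)\to(g,Y^4,h)\to\Pi
\]
shows that $\Pi$ is tame over $R_s$.

Now let $K$ be a field in which $s=0$. Then $\eta\delta=1$ in $K$, so $B\otimes K$ is a field or is $K\times K$. Suppose $\Pi(v,z)=0$. Either $\mu=0$, or $\mu$ lies in one factor of $K\times K$. In the second case $v^2=zt\mu^2$ forces $v$ into the same factor. In both cases $\mu\wedge v=0$. Hence $z=0$, and then $v=0$.
\end{proof}

We can now push a map down along a double cover, provided that it is tame near the ramification.

\begin{proposition}\label{push}
Let $s\in R$ be comaximal with $\delta$. Let $\Phi:V\to V'$ be an anisotropic map of projective $B$-modules. Suppose that it is tame in some bases over $B_s$, with the moves \textup{(U)} involving only units of $R_s$. Then there is an anisotropic map of $R$-modules $V\oplus R\to V'\oplus R$ that is tame over $R_s$.
\end{proposition}

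\begin{proof}
Regard $\Phi$ as a polynomial map over $R$. It is anisotropic over $R_\delta$, because there $B\otimes K$ is a product of fields. Each move (E) or (U) over $B_s$ is a product of such moves over $R_s$.

Let $\epsilon=s^N$, and choose $\lambda,\eta\in R$ with $\lambda\epsilon^8+\eta\delta=1$. Adjoin a new coordinate $z$ as a last entry. In the sequence of moves defining $\Phi$, replace each squaring of an entry $y=X+Yt$ by the following operation on $y$ and the current last entry $z$:
\[
(y,z)\longmapsto\bigl(y^2-\epsilon^2zt,\ \eta z^2-4\lambda\epsilon^4Y^4\bigr).
\]
This is the map of Proposition \ref{formula} for $M=B$ and $\mu=\epsilon$. The resulting map $\widetilde\Phi$ is therefore tame over $R_s$.

Let $W$ be the $R$-module of polynomial maps $V\oplus R\to V'\oplus R$. Treating $\epsilon,\lambda,\eta$ as indeterminates and setting $\epsilon=0$, we see that
\[
\widetilde\Phi=\bigl(\Phi(v),\ \eta^{m-1}z^m\bigr)+\epsilon\,\Theta(\epsilon,\lambda,\eta).
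\]
Here $m$ is a power of $2$, and $\Theta$ is a polynomial with coefficients in $W_s$ that does not depend on $N$. For large $N$, the term $\epsilon\Theta$ comes from $sW$. So $\widetilde\Phi$ extends to an element of $W$ that is congruent to $(\Phi(v),\eta^{m-1}z^m)$ modulo $s$. Since $\eta\delta\equiv1\pmod s$, this extension is anisotropic.
\end{proof}

\begin{convention}
For the rest of the note, $A$, $I$ and $S$ are as in Question \ref{qu}, and $\fa=IS$. Thus $S$ is regular and $\fa$-adically complete, and $S/\fa=A/I$ is Cohen--Macaulay of dimension at most three. Let $G\subset SK_0(S)$ be the subgroup generated by the classes $\beta(E)$ with $E$ special.
\end{convention}

Let $T$ be a finite $S$-algebra with $\dim T/\fa T\le e$, where $e\ge1$. Projective modules over $T$ and over $T/\fa T$ have the same isomorphism classes. We use the following standard facts.
\begin{itemize}
\item Every class of rank at least $e$ is the class of a projective module. A module of rank greater than $e$ is determined by its class. Unimodular rows of length at least $e+2$ form a single elementary orbit. These are theorems of Serre and Bass \cite{Ba}.
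\item The $\gamma$-filtration of $K_0(T)$ is multiplicative, $F^1$ consists of the classes of rank zero, $F^2=SK_0(T)$, and $F^{e+1}=0$ \cite{FL}. In particular $SK_0(T)^2=0$ when $e\le3$.
\end{itemize}

\begin{lemma}\label{modG}
Let $P,P'$ be projective $S$-modules of the same rank $n\ge6$ with $[P']-[P]\in G$. Then $P\leadsto P'$.
\end{lemma}

\begin{proof}
Let $E$ be special, and make it a normed module by Lemma \ref{special}. By the theorems of Serre and Bass, $P\cong E\oplus S\oplus P''$ for some $P''$. For even $m$, Proposition \ref{power} and Lemma \ref{normed} then give $P\leadsto P_1$ with
\[
[P_1]=[P]+(m^2-1)\beta(E).
\]
Let $E^-$ be the special module whose transition matrix is inverse to that of $E$. Whitehead's lemma and Lemma \ref{patch} show that $E\oplus E^-$ is free, so $\beta(E^-)=-\beta(E)$. Since
\[
\beta(E)=12\,(2^2-1)\,\beta(E)+(6^2-1)\,\beta(E^-),
\]
we can add $\beta(E)$, and likewise $-\beta(E)$, in finitely many steps.
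\end{proof}

By a \emph{curve} we mean a possibly empty subscheme $C=V(\fc)$ of $\Spec S$, where $\fc$ is locally generated by a regular sequence of length two and $\dim S/(\fc+\fa)\le1$. A vector bundle on $C$ is determined by its rank and determinant. The group $\Pic C$ is divisible, since it is the Picard group of an affine $k$-scheme of dimension at most one. For $\Lambda\in\Pic C$ put
\[
\gamma(C,\Lambda)=[\Lambda]-[\cO_C]\in K_0(S).
\]
This class is additive in $\Lambda$.

Suppose that $\fc/\fc^2$ is free. Serre's construction \cite{Se} gives an exact sequence $0\to S\to E\to\fc\to0$ with $E$ projective of trivial determinant, so $[\cO_C]=-\beta(E)$. As $E/\fc E$ is free, $E_a$ is free for some $a\equiv1\pmod\fc$. Also $E_{1-a}$ maps onto $S_{1-a}$, so it is free. Thus $E$ is special and $[\cO_C]\in G$.

\begin{lemma}\label{generate}
For every $\nu\in SK_0(S)$ there are a curve $D$ with free conormal module and a line bundle $\Lambda$ on $D$ such that $\nu\equiv56\,\gamma(D,\Lambda)\pmod G$.
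\end{lemma}

\begin{proof}
Write $\nu=[Q]-3$, where $Q$ has rank three and trivial determinant. A general map $(A/I)^2\to Q/\fa Q$ vanishes nowhere and has rank one only in codimension at least two. Lift it to $S^2\to Q$, and let $\fc$ be the ideal of its $2\times2$ minors. Near each closed point of $V(\fc)$, the ideal $\fc$ has two generators. They form a regular sequence on $A/I$, hence also on $S$. So $C=V(\fc)$ is a curve, the sequence $0\to S^2\to Q\to\fc\to0$ is exact, and $\nu=-[\cO_C]$.

For $m=2,3$ choose $\Lambda_m\in\Pic C$ with $\Lambda_m^{m-1}\cong\det(\fc/\fc^2)^{-1}$, and write $\fc/\fc^2=K_m\oplus\Lambda_m$. Lift $K_m$ to an invertible module over $S/\fc^m$, and lift its inclusion to a map into $\fc/\fc^m$. The image defines a curve $C_m$. Locally $\fc=(x,y)$ and $C_m$ has ideal $(y,x^m)$. The conormal module of $C_m$, restricted to $C$, has determinant $K_m\otimes\Lambda_m^m\cong\cO_C$. Hence it is free and $[\cO_{C_m}]\in G$.

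The module $\cO_{C_m}$ has a filtration with quotients $\Lambda_m^i$, $0\le i<m$. Therefore
\[
[\cO_{C_3}]-[\cO_{C_2}]=[\cO_C]+\gamma(C,\Lambda'),\qquad\Lambda'=\Lambda_3^3\otimes\Lambda_2^{-1},
\]
and $\nu\equiv\gamma(C,\Lambda')\pmod G$. Take $D=C_2$, and choose $\Lambda\in\Pic D=\Pic C$ with $\Lambda^{112}=\Lambda'$. Since $\gamma(D,\Lambda)=2\gamma(C,\Lambda)$, we are done.
\end{proof}

\begin{lemma}\label{seven}
Let $D$ be a curve with free conormal module, let $\Lambda\in\Pic D$, and put $\gamma=\gamma(D,\Lambda)$. There are modules $V_1\leadsto V_1'$ of rank seven with
\[
[V_1]\equiv7+56\gamma,\qquad[V_1']\equiv7\pmod G .
\]
\end{lemma}

\begin{proof}
\emph{The first cover.} Choose an isomorphism $\Lambda\oplus\Lambda^{-1}\cong\cO_D^2$. The endomorphism $(1,-1)$ is a unimodular element of $\mathfrak{sl}_2(\cO_D)=\cO_D^3$. It lies in the elementary orbit of a basis vector, so it lifts to a unimodular $\varphi\in\mathfrak{sl}_2(S)$. Put $\delta=\varphi^2$ and $B=S[t]/(t^2-\delta)$, and let $L_0$ be $S^2$ with $t$ acting as $\varphi$. Write $\pi_*:K_0(B)\to K_0(S)$ for restriction of scalars. Since $\beta(L_0)=0$, Lemma \ref{normed} gives $\pi_*[L_0^j]=2$ for all $j\ge1$.

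We have $\delta=1$ on $D$, so the preimage of $D$ in $\Spec B$ is the disjoint union of two copies of $D$. Let $D^+$ be the copy on which $t=1$. Then $L_0|_{D^+}\cong\Lambda$.

\emph{The second cover.} Serre's construction applied to $D^+$ gives a $B$-module $E$ of rank two and trivial determinant with $\beta(E)=-[\cO_{D^+}]$. As above, $E_a$ and $E_{1-a}$ are free for some $a\in B$ equal to $1$ on $D^+$. We may replace $a$ by $a\delta$. Lemma \ref{special} then makes $E$ a normed module $M_0$ over an algebra $B'=B[t']/(t'^2-\delta')$, with $t'$ acting modulo $\delta$ as $\operatorname{diag}(1,-1)$ on a free module. Thus $\delta'\equiv1\pmod\delta$, and $M_0/\delta M_0$ is free over $B'/\delta B'$.

Put $M=M_0^2$ and $L=L_0^2$. By Lemma \ref{normed}, $L$ is free modulo $t$, and $M$ is free modulo each of the comaximal elements $t'$ and $\delta$. Choose $\xi\in L$ generating modulo $t$, and $\mu\in M$ generating modulo $t'\delta$. By prime avoidance we may assume that they also generate at the minimal primes of $\fa B$ and $\fa B'$ respectively. Then $q(\mu)\in B$ is comaximal with $\delta'$. The element
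\[
s=N_{B/S}(q(\mu))\,q(\xi)\in S
\]
is comaximal with $\delta$ and lies in no minimal prime of $\fa$.

\emph{The map.} Proposition \ref{formula}, applied over $B$, gives an anisotropic map
\[
(M\otimes_BL)\oplus L^2\longrightarrow(M^2\otimes_BL^2)\oplus L^4
\]
that is tame over $B_s$. Proposition \ref{push} turns it into an anisotropic map $V\to V'$ of $S$-modules of rank seven, tame over $S_s$, where
\[
V=(M\otimes_BL)\oplus L^2\oplus S,\qquad V'=(M^2\otimes_BL^2)\oplus L^4\oplus S .
\]
In $K_0(B)$ we have $[M]=2+4\beta(E)$ and $[M^2]=2+16\beta(E)$. Moreover $\pi_*\bigl(\beta(E)[L_0^j]\bigr)=-[\cO_D]-j\gamma$. It follows that
\[
[V]=7-4[\cO_D]-8\gamma,\qquad[V']=7-16[\cO_D]-64\gamma .
\]

\emph{Changing the source.} We have $\gamma=-\pi_*\bigl(\beta(E)([L_0]-1)\bigr)$. The product inside lies in $F^3K_0(B)$, and $\dim B/(\fa,s)\le2$. So $\gamma$ vanishes in $K_0(S/sS)$. Choose a projective module $F$ of rank six with $[F]=6+64\gamma$. Then $F/sF$ is stably free, and hence free. Lemma \ref{transplant} gives $V_1\leadsto V_1'$ with
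\[
[V_1]=7-4[\cO_D]+56\gamma,\qquad[V_1']=7-16[\cO_D].
\]
Since $[\cO_D]\in G$, the lemma follows.
\end{proof}

We can now answer Question \ref{qu}.

\begin{theorem}\label{thm1}
If $P$ is a projective $S$-module of rank $n\ge7$, then $P\leadsto S^n$.
\end{theorem}

\begin{proof}
Write $P\cong P_0\oplus L$ with $L=(\det P)^{-1}$. Then $P\leadsto P_0\oplus L^2$, and the latter has trivial determinant. So we may assume that $\det P$ is trivial and, after splitting off a free summand, that $n=7$. Apply Lemma \ref{generate} to $[P]-7$, and let $V_1,V_1'$ be the modules given by Lemma \ref{seven}. Lemma \ref{modG} gives the first and last steps of
\[
P\leadsto V_1\leadsto V_1'\leadsto S^7. \qedhere
\]
\end{proof}

\begin{corollary}\label{thick}
There is a local complete intersection ideal $J\subset A$ with $\sqrt J=\sqrt I$ and $J/J^2$ free, such that the cycle of $V(J)$ is a positive multiple of the cycle of $V(I)$.
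\end{corollary}

\begin{proof}
Lift $I/I^2$ to a projective $S$-module $P^*$, and lift $P^*\to I/I^2$ to a surjection $P^*\to\fa$. This surjection is an element $v\in P$ with order ideal $\fa$. Let $\Phi:P\to S^n$ be anisotropic. The entries of $\Phi(v)$ generate an ideal with radical $\sqrt\fa$, which therefore contains a power of $\fa$. Its preimage $J$ in $A$ has radical $\sqrt I$, and $J/J^2$ is generated by $n$ elements. Hence $J$ is a local complete intersection and $J/J^2$ is free.

The algebra $T=\Sym(P^*)/(\Phi)$ is finite over $S$. It is a relative complete intersection, so it is flat. After raising the last entry of $\Phi$ to a suitable power on each connected component of $\Spec S$, we may assume that $T$ has constant rank $m$.

Localize at a minimal prime of $\fa$, and let $x=(x_1,\dots,x_n)$ be coordinates on $P$. Then $S/JS=T/(x-v)$, the local ring $T$ is Cohen--Macaulay, and the $x_i$ are nilpotent in $T$. Writing $e$ for multiplicity, we obtain
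\[
\operatorname{length}(S/JS)=e(x-v;T)=e(v;T)=m\,e(v;S)=m\operatorname{length}(S/\fa). \qedhere
\]
\end{proof}

Recall Boraty\'nski's theorem \cite{Bo1}: if $J=(f_1,\dots,f_n)+J^2$, then $(f_1,\dots,f_{n-1})+J^{(n-1)!}$ is the image of a projective module of rank $n$. Combining it with Corollary \ref{thick} and the Quillen--Suslin theorem, we get the following.

\begin{corollary}\label{affine}
Every local complete intersection threefold in $\mathbb A^N_k$, $N\ge10$, is a set theoretic complete intersection.
\end{corollary}

For general $A$ we need a replacement for the Euler class computation of \cite{Ze}. We deduce it from known results in $\mathbb A^1$-homotopy theory.

\begin{lemma}\label{global}
Let $X=\Spec A$ have dimension at most $2n-3$. Let $J$ be a local complete intersection ideal of height $n$ with $J/J^2$ free, and suppose that the class of $V(J)$ in $CH^n(X)$ is torsion. Then $J$ is a set theoretic complete intersection.
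\end{lemma}

\begin{proof}
Let $Q$ be the quadric $\sum_{i=1}^nx_iy_i=z(1-z)$, and let $\fj=(x_1,\dots,x_n,z)$. We use the following results, where brackets denote $\mathbb A^1$-homotopy classes.
\begin{enumerate}
\item[(a)] $Q$ is equivalent to the simplicial suspension of $\mathbb A^n\setminus0$, and $V(\fj)$ generates $CH^n(Q)=\mathbb Z$ \cite{ADF}.
\item[(b)] $Q$ is $(n-1)$-connected, $\pi_n(Q)=\mathbf K_n^{MW}$, and $[Q,Q]=GW(k)=\mathbb Z$. Moreover $\pi_i(Q)=\pi_{i-1}(\mathbb A^n\setminus0)$ for $i\le2n-3$ \cite{Mo}.
\item[(c)] In our range of dimensions, $[X,Q]$ is the abelian group of simplicially stable maps \cite{AF}.
\item[(d)] Since $-1$ is a sum of squares in $k$, the space $\mathbb A^n\setminus0$ is rationally equivalent to $K(\mathbb Q(n),2n-1)$ \cite{AFH}.
\item[(e)] Vector bundles of rank $n$ on $X$ are classified by $[X,BGL_n]$ \cite{AHW}.
\end{enumerate}

By Nakayama's lemma, $J=(f_1,\dots,f_n,e)$ with $e(1-e)\in(f_1,\dots,f_n)$. So there is a morphism $\omega:X\to Q$ that pulls $\fj$ back to $J$. In the same way, there is $\phi_m:Q\to Q$ that pulls $\fj$ back to $(x_1,\dots,x_{n-1})+\fj^m$. It acts by $m$ on $CH^n(Q)$. By (b) and (c), it also acts by $m$ on $[X,Q]$.

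The Postnikov tower gives a finite filtration of $[X,Q]$ by subquotients of the groups $H^i(X,\pi_i(Q))$, $n\le i\le2n-3$. For $i>n$, (b) and (d) identify $\pi_i(Q)\otimes\mathbb Q$ with the motivic cohomology sheaf $\mathcal H^{2n-i}(\mathbb Q(n))$. Its Gersten resolution has length at most $n$, so these groups are torsion. The map $H^n(X,\mathbf K_n^{MW})\to CH^n(X)$ has torsion kernel, because the Witt rings of fields containing $k$ are killed by $2$. The image of $\omega$ in $CH^n(X)$ is the class of $V(J)$. Hence $\omega$ is torsion, and $\phi_m\omega$ is null-homotopic for some $m\ge1$.

By Boraty\'nski's theorem, some vector bundle of rank $n$ on $Q$ maps onto an ideal with radical $\fj$. Its pullback along $\phi_m\omega$ is free by (e), and it maps onto an ideal with radical $\sqrt J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}]
Part (1) is contained in Corollary \ref{thick}, and the last assertion is Corollary \ref{affine}. For (2), we have $\dim A\le n+3\le2n-3$, so Lemma \ref{global} applies to the ideal $J$ of Corollary \ref{thick}. Finally, $c_n([A/I])=(-1)^{n-1}(n-1)!\,[V(I)]$, so the class of $V(I)$ is torsion whenever $[A/I]$ is.
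\end{proof}

\end{document}
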